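\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ov}{\overline}
\newcommand{\adj}{\operatorname{adj}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On four-dimensional semifields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a prime power. For $q\ge 19$ we classify the semifields of dimension four over $\F_q$: up to isotopy and Knuth's operations, they form four explicit families. The number of isotopy classes has order of magnitude $q^4$. For every $q$, a commutative semifield of dimension four is isotopic to a field or to a Dickson semifield.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a prime power, and put $F=\F_q$, $K=\F_{q^2}$ and $L=\F_{q^4}$. A {\it presemifield} of dimension $n$ over $F$ is a bilinear product $*:A\times B\to C$ of $n$-dimensional $F$-spaces with no zero divisors. It is a {\it semifield} if $A=B=C$ and it has an identity. Two presemifields are {\it isotopic} if they differ by $F$-linear bijections of the three spaces, and every isotopy class contains a semifield. Knuth \cite{knuth} observed that permuting the arguments of the trilinear form
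\[
T(x,y,z):=z(x*y),\qquad (x,y,z)\in A\times B\times C^*,
\]
again gives a presemifield. We call two presemifields {\it equivalent} if they are isotopic after such a permutation.

Finite semifields were first studied by Dickson \cite{dickson}. They coordinatize the translation planes whose duals are also translation planes, and the commutative ones of odd order correspond to quadratic planar functions; see the survey \cite{lp}. In dimension two there are only fields. In 1977 Menichetti \cite{men1} showed that in dimension three there are only fields and the twisted fields of Albert \cite{albert}. He later treated prime dimensions over large fields \cite{men2}, starting from the observation that the determinant of multiplication cannot be absolutely irreducible.

In dimension four, Cardinali, Polverino and Trombetti \cite{cpt} classified the semifields with a nucleus of order $q^2$. Without such a hypothesis, complete lists have been found by computer for $q\le7$ \cite{kleinfeld,dempwolff,crr}. The commutative case was done by computer for $q\le 9$ by Lavrauw and Sheekey \cite{ls}. In this paper we solve the general problem for $q\ge19$ and the commutative problem for all $q$. As in \cite{men2}, we first factor the determinant. We then recover the product from the cokernel of multiplication, using the correspondence between linear matrices and sheaves described in \cite{beauville}.

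Write $N$ for the norm from $L$ to $F$, and put $\bar z=z^q$ and $\nu(z)=z\bar z$ for $z\in K$. The four families are as follows.

\medskip\noindent{\bf (I)} On $L$, let $x*y=xy+\gamma x^qy^{q^2}$, where $N(\gamma)\ne1$.

\medskip\noindent{\bf (II)} On $K^2$, let
\[
(u,w)*(\xi_1,\xi_2)=\bigl(u\xi_1+(\lambda_1w+\lambda_2\bar w)\xi_2,\ (\mu_1w+\mu_2\bar w)\xi_1+\bar u\xi_2\bigr),
\]
where $\beta:=\lambda_1\mu_1=\ov{\lambda_2\mu_2}$ and $\alpha:=\lambda_1\mu_2+\lambda_2\mu_1\notin F$.

\medskip\noindent{\bf (III)} On $L$, let
\[
x*y=P+\gamma R^{q^3}-\delta^qR^{q^2},\qquad P=xy^{q^2}-\kappa^{q+1}x^{q^2}y,\quad R=xy^q+\kappa x^qy,
\]
where $\kappa=\gamma\delta$ and $N(\gamma),N(\delta),N(\kappa)\notin\{0,1\}$.

\medskip\noindent{\bf (IV)} Take $\lambda_i,\mu_i,\beta$ as in (II), and $\kappa,\rho,\sigma\in K$ with $\nu(\kappa)\ne1$ and
\begin{equation}\label{eqn_cond}
\nu\bigl(\nu(\sigma)\mu_2-\nu(\rho)\bar\lambda_1\bigr)\ne\nu(\kappa)\,\nu\bigl(\nu(\sigma)\bar\mu_1-\nu(\rho)\lambda_2\bigr).
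\end{equation}
For $x=(u,w)$, $y=(s,t)$ and $\xi=(\xi_1,\xi_2)$ in $K^2$, define $r(x,y)$ and $\iota(\xi)$ in $K^4$ by
\begin{align*}
r_1&=ut+w\bar s,& r_2&=\kappa u\bar t+\bar w\bar s,\\
r_3&=\kappa w\bar t-\bar wt,& r_4&=us-\bar\kappa\bar u\bar s+(1-\nu(\kappa))\bar\beta\bar w\bar t,
\end{align*}
and
\begin{gather*}
\iota_1=\rho\lambda_2\xi_2+\ov{\sigma\mu_1\xi_1},\qquad
\iota_2=-\rho\lambda_1\xi_2-\ov{\sigma\mu_2\xi_1},\qquad
\iota_3=\rho\xi_1+\ov{\sigma\xi_2},\\
\iota_4=\sigma\lambda_1\mu_2\xi_2+\ov{\rho\lambda_1\mu_2\xi_1}+\bar\kappa\bigl(\rho\lambda_2\mu_1\xi_1+\ov{\sigma\lambda_2\mu_1\xi_2}\bigr).
\end{gather*}
Let $x*y$ be the class of $r(x,y)$ in the $F$-space $K^4/\iota(K^2)$.

\medskip
Families (I) and (II) are those covered by \cite{cpt}. We do not know (III), or the general member of (IV), from the literature.

\begin{thm}\label{thm_main}
The products {\rm(I)--(IV)} are presemifields for every $q$. If $q\ge19$, then every presemifield of dimension four over $\F_q$ is equivalent to one of them.
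\end{thm}

For $q\le17$ the proof shows that any further example comes from a K3 surface with no rational point. We do not determine those examples.

\begin{thm}\label{thm_count}
There are absolute constants $c_1,c_2>0$ such that the number of isotopy classes of semifields of dimension four over $\F_q$ lies between $c_1q^4$ and $c_2q^4$. All but $O(q^2)$ of them are equivalent to members of {\rm(IV)}.
\end{thm}

\begin{thm}\label{thm_comm}
For every $q$, a commutative semifield of dimension four over $\F_q$ is isotopic to $\F_{q^4}$ or, if $q$ is odd, to Dickson's semifield
$(a,b)*(c,d)=(ac+j\bar b\bar d,\,ad+bc)$ on $K^2$, where $j$ is a fixed nonsquare of $K$.
\end{thm}

Theorem \ref{thm_comm} uses \cite{ls} for $q\le9$. No other computer result is needed.

\section{Preliminaries}

From now on all presemifields have dimension four. Varieties and sheaves are taken over an algebraic closure $k$ of $F$, and {\it rational} means defined over $F$. A $K$-valued coordinate $u$ gives two independent coordinates $u,\bar u$ over $k$. Likewise an $L$-valued coordinate $x$ gives four coordinates $x_i=x^{q^i}$, with $i$ read modulo $4$.

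Let $M(x)$ be the matrix of $y\mapsto x*y$, let $\Delta=\det M$, and let $X\subset\PP(A)$ be the surface $\Delta=0$. There is one such surface for each argument of $T$, and none has a rational point. By the Chevalley--Warning theorem, a quartic form on $A$ with no nontrivial rational zero is irreducible over $F$. So $\Delta$ is squarefree, and either it is absolutely irreducible or $\Delta=Q\bar Q$ for a quadratic form $Q$ over $K$.

The pairs of endomorphisms $(g,h)$ with $T(gx,y,z)=T(x,hy,z)$ form a field of order $q$, $q^2$ or $q^4$, and similarly for the other two pairs of arguments. These three fields are the {\it nuclei} \cite{lp}. We call a nucleus {\it large} if it is not $F$. The defining equations are linear, so a nonscalar solution over $k$ already gives a large nucleus. A presemifield with a large nucleus is equivalent to a product $a(x)\xi$, where $\xi\in K^2$ and $a$ is a $2\times2$ matrix of linear forms over $K$.

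\begin{lemma}\label{lem_fam}
The products {\rm(I)--(IV)} are presemifields.
\end{lemma}
\begin{proof}
For (I), take norms. The determinant of (II) over $K$ is
\begin{equation}\label{eqn_Q}
u\bar u-\beta w^2-\bar\beta\bar w^2-\alpha w\bar w.
\end{equation}
As $\alpha\notin F$, it vanishes on $K^2$ only for $u=w=0$.

In (III) we have the identity
\begin{equation}\label{eqn_rel3}
xR^q-x^qP-\kappa^qx^{q^2}R=0.
\end{equation}
It gives $x^q(x*y)=\eta-(\delta\eta)^q$, where $\eta=xR^q+\gamma x^qR^{q^3}$. If $x\ne0$ and $x*y=0$, the three norm conditions give in turn $\eta=0$, $R=0$ and $y=0$.

For (IV), define $r'_x:K^4\to K^2$ and $\Gamma:K^2\to K^2$ by
\begin{align*}
r'_x(z)&=\bigl(\bar wz_1-wz_2+uz_3,\ wz_4-u\bar z_2+\bar\kappa\bar uz_1+\bar\beta\bar w(\bar z_3+\bar\kappa z_3)\bigr),\\
\Gamma(\eta)&=\bigl(\rho\eta_1+\ov{\sigma\eta_2},\ \sigma\mu_2\eta_1+\ov{\rho\lambda_1\eta_2}+\bar\kappa(\rho\lambda_2\eta_2+\ov{\sigma\mu_1\eta_1})\bigr).
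\end{align*}
Let $a(x)\xi$ be the product (II). Comparing the coefficients of the monomials in $u,\bar u,w,\bar w$, we obtain
\begin{equation}\label{eqn_rel4}
r'_x(r(x,y))=0,\qquad r'_x(\iota(\xi))=\Gamma(a(x)\xi).
\end{equation}
If $(\rho,\sigma)\neq(0,0)$, the first coordinate of $\Gamma$ vanishes exactly on the vectors $(\bar\sigma c,-\bar\rho\bar c)$ with $c\in K$. There the second coordinate equals
\[
\bigl(\nu(\sigma)\mu_2-\nu(\rho)\bar\lambda_1\bigr)c+\bar\kappa\bigl(\nu(\sigma)\bar\mu_1-\nu(\rho)\lambda_2\bigr)\bar c.
\]
So \eqref{eqn_cond} says precisely that $\Gamma$ is bijective. By \eqref{eqn_rel4} the map $\iota$ is then injective, and $K^4/\iota(K^2)$ has dimension four.

Suppose that $x\ne0$ and $r(x,y)=\iota(\xi)$. Then $\xi=0$ by \eqref{eqn_rel4}, so $r(x,y)=0$. If $w\ne0$, then $r_3=0$ gives $t=0$ and $r_1=0$ gives $s=0$. If $w=0$, then $r_1=0$ gives $t=0$ and $r_4=0$ gives $s=0$.
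\end{proof}

\begin{lemma}\label{lem_E}
Let $Q$ be a quadratic form over $K$ with no nontrivial zero in $A$, and let $E$ be the curve $Q=\bar Q=0$. Up to a scalar factor of $Q$, one of the following holds.
\begin{enumerate}
\item[(a)] In suitable coordinates $(u,w)\in K^2$, the form $Q$ is \eqref{eqn_Q} with $\alpha\notin F$. The curve $E$ is the union of the conic $E_1=\{\bar w=0,\ u\bar u=\beta w^2\}$ and its conjugate $E_2$.
\item[(b)] In a suitable coordinate $x\in L$, we have $Q=x_0x_2-cx_1x_3$ with $c\in K$. The curve $E$ is the quadrilateral $x_0x_2=x_1x_3=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The quartic $Q\bar Q$ is squarefree, so $E$ is a connected, nonplanar complete intersection of degree four. Its components have geometric genus at most one. Such a curve has a rational point if it is defined over $F$, so Frobenius fixes no component. The curve $E$ is not a pair of conjugate double lines, since these would meet in a rational point. Hence $E$ is reduced and consists of two conjugate conics, two pairs of conjugate skew lines, or four lines permuted cyclically.

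In the first two cases $E$ is the union of a plane conic over $K$, possibly a line pair, and its conjugate. Let $\bar w=0$ and $w=0$ be their planes. Then $w\bar w$ lies in the pencil spanned by $Q$ and $\bar Q$. Any other rational member is anisotropic on the line $w=\bar w=0$, so it is the orthogonal sum of a norm form $u\bar u$ and a binary form in $w$. This gives (a).

In the third case, by connectedness each line meets its Frobenius image. The four intersection points are conjugate and span $\PP(A)$. Taking them as coordinate points gives (b), after replacing $x$ by $x^q$ if necessary.
\end{proof}

The next lemma recovers the classification of \cite{cpt} in the coordinates that we need.

\begin{lemma}\label{lem_two}
Let $a$ be a $2\times2$ matrix of linear forms over $K$ whose determinant $Q$ has no nontrivial zero in $A$. Up to row and column operations, $a(x)\xi$ is of type {\rm(II)} in case {\rm(a)}. In case {\rm(b)} it is of type {\rm(I)}, possibly after replacing $x$ by $x^q$, and $\gamma=0$ exactly when $Q$ is reducible over $k$. If $Q$ is an irreducible cone, then $q$ is odd and the product is unique up to isotopy.
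\end{lemma}
\begin{proof}
First let $Q$ be absolutely irreducible. It is classical that $Q$ determines $a$ up to row and column operations and transposition, the last corresponding to the choice of a ruling.

In case (a), the form $\beta w^2+\alpha w\bar w+\bar\beta\bar w^2$ splits over $K$: it is either degenerate, which forces $q$ to be odd, or hyperbolic by Witt cancellation. The two orders of its factors give (II) and its transpose. If $Q$ is a cone, the factors are proportional. Taking one of them as a new coordinate $w$, we get $a=\left(\begin{smallmatrix}u&w\\ jw&\bar u\end{smallmatrix}\right)$. Here $j$ must be a nonsquare of $K$, and scaling $w$ changes $j$ by any square.

In case (b), choose $\gamma$ with $\gamma^{1+q^2}=c$. The $K$-linear map $\xi\mapsto x\xi+\gamma x^q\xi^{q^2}$ has determinant $Q$. Its transpose is $\xi\mapsto x\xi+\gamma^{q^2}x^{q^3}\xi^{q^2}$, which takes the same shape when $x$ is replaced by $x^q$ and $\xi$ by a multiple of $\xi^{q^2}$. There are no zero divisors, so $N(\gamma)\ne1$.

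Finally let $Q=x_0x_2$. The matrices $a(x)$ with $x_0=0$ have a common kernel or a common image, so $a$ is triangular over $L$. Thus $a(x)\xi=x_i\eta$ for some nonzero constant vectors $\xi,\eta$ and some $i\in\{0,2\}$. Together with their conjugates over $K$, these vectors form bases in which $a$ is diagonal. So the product is that of the field $L$.
\end{proof}

\section{The quartic surfaces}

Define a sheaf $\cF$ on $\PP(A)$ by the exact sequence
\begin{equation}\label{eqn_F}
0\longrightarrow C^*\otimes\cO(-1)\xrightarrow{\ M^{\mathsf T}\ }B^*\otimes\cO\longrightarrow\cF\longrightarrow0 .
\end{equation}
It is an $\cO_X$-module of depth two, and its fibre at $x$ is dual to $\ker M(x)$. It is invertible on $X$ wherever $M$ has rank three. By \eqref{eqn_F}, the sheaves $\cF(-1)$ and $\cF(-2)$ are {\it acyclic}, meaning that all their cohomology groups vanish. The points where $M$ has rank at most two are singular on $X$.

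\begin{lemma}\label{lem_K3}
Suppose that $\Delta$ is absolutely irreducible. Then $X$ has at worst rational double points, and $q\le17$. If its minimal resolution has $m$ exceptional curves, then $q\le19-m$.
\end{lemma}
\begin{proof}
We use standard facts on surfaces from \cite{badescu}. Let $Y$ be the minimal resolution of the normalization of $X$, and let $H$ be the pullback of a general plane section. The surface $Y$ has no rational point. A generator of $\omega_X\cong\cO_X$ gives a rational canonical divisor $-D$ on $Y$. The image of $D$ on the normalization is the conductor, and $-D$ is nef on the exceptional curves, so $D$ is effective by the negativity lemma.

Suppose that $D\ne0$. Then $Y$ is birationally ruled over a curve of some genus $g$. If $g=0$, then $|Y(F)|\equiv1\pmod q$, which is false. If $g=1$, the ruling is defined over $F$ and its base has a rational point. The fibre above this point is a tree of smooth curves of genus zero, so it has a rational point too. Hence $g\ge2$.

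A horizontal component $\Sigma$ of $D$ has $\Sigma\cdot(\Sigma-D)=2p_a(\Sigma)-2>0$, so it occurs in $D$ at least twice. As $D$ has degree two on a fibre, its horizontal part is $2\Sigma$, and $\Sigma$ is defined over $F$. The curve $H$ is integral and horizontal, so $D\cdot H=6-2p_a(H)\le2$ and $\Sigma\cdot H\le1$. The image of $\Sigma$ in $X$ is therefore a rational point or a rational line, which is impossible.

So $D=0$, the surface $X$ has at worst rational double points, and $Y$ is a K3 surface. The group $H^2(Y,\mathbb Q_\ell)$ has dimension $22$. The class $H$ and the exceptional curves span a subspace of dimension $m+1$ on which Frobenius is $q$ times a permutation fixing $H$. The other eigenvalues have absolute value $q$ \cite{deligne}. Thus
\[
0=|Y(F)|\ge q^2+1+q-(21-m)q,
\]
and $q\le19-m$. If $q=19$, then $X$ is smooth and $\cF(-1)$ is a rational line bundle. By Riemann--Roch it has self-intersection $-4$, so it is independent of $H$. This gives $|Y(F)|\ge q^2+1+2q-20q>0$, a contradiction.
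\end{proof}

\begin{lemma}\label{lem_curve}
If $M$ has rank at most two along a curve, then some nucleus is large.
\end{lemma}
\begin{proof}
By Lemma \ref{lem_K3} we have $\Delta=Q\bar Q$. The singular curves of $X$ are the components of $E$ and, if $Q=x_0x_2$, two further conjugate skew lines. So $M$ has rank at most two either on all of $E$ or on two conjugate skew lines defined over $K$.

In the first case $\adj M=\bar QN_1+QN_2$ with $N_1,N_2$ linear, because $E$ is a reduced complete intersection. From $M\adj M=(\adj M)M=Q\bar QI$ we get constant matrices $g,h$ with
\[
MN_1=Qg,\qquad MN_2=\bar Q(I-g),\qquad N_1M=Qh.
\]
Then $gM=Mh$. If $g$ were scalar, then $\Delta$ would divide $Q^4$ or $\bar Q^4$. So a nucleus is large.

In the second case write the two lines as subspaces $A_0,\bar A_0$ of $A\otimes K$. By Kronecker's normal form for pencils, there are subspaces $B_0\subset B\otimes K$ and $Z_0\subset C^*\otimes K$ with $\dim B_0+\dim Z_0=6$ and $T(A_0,B_0,Z_0)=0$. If both have dimension three, we can choose nonzero rational vectors $y\in B_0\cap\bar B_0$ and $z\in Z_0\cap\bar Z_0$. Then $T(A,y,z)=0$, which is impossible. By symmetry we may assume that $\dim B_0=2$, so $A_0*B_0=0$ and $B_0\cap\bar B_0=0$. The projections onto $A_0$ along $\bar A_0$ and onto $\bar B_0$ along $B_0$ now give a nonscalar solution of the equations of a nucleus.
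\end{proof}

{\bf Until the end of the proof of Lemma \ref{lem_L}, we assume that $\Delta=Q\bar Q$ and that no nucleus is large.} By Lemma \ref{lem_curve}, each of the three surfaces has only finitely many points of rank at most two.

\begin{lemma}\label{lem_F}
The form $Q$ is absolutely irreducible. Let $\cF_1,\cF_2$ be the subsheaves of $\cF$ annihilated by $Q,\bar Q$, and put $\cL=\cF/(\cF_1\oplus\cF_2)$. Then:
\begin{enumerate}
\item $\cF_1$ is isomorphic to the ideal sheaf of a line on the quadric $Q=0$;
\item $\cL$ is a rational torsion-free sheaf of rank one on $E$, and $\cL(-1)$ is acyclic;
\item multiplication by $\bar Q$ gives a map $\cF\to\cF_1(2)$ which has kernel $\cF_2$, is onto outside a finite set, and induces an injection $\cL\to\cF_1(2)|_E$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each irreducible component of $X$, let $\cF_i$ be the subsheaf of $\cF$ annihilated by its equation. The quotient $\cF/\cF_i$ embeds in a twist of $\cF$. So $\cF_i$ has depth two and is a reflexive sheaf of rank one on that component. The sum of the $\cF_i$ is direct. Outside a finite set, the quotient of $\cF$ by this sum is invertible on the double curve of $X$.

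The invariant $d(\mathcal H)=\chi(\mathcal H(-1))-\chi(\mathcal H(-2))$ is additive and vanishes for $\cF$. Hence $-\sum_id(\cF_i)$ is the degree of the double curve. The summands are equal by conjugacy. For four planes the double curve has degree six, which is not divisible by four. So $Q$ is absolutely irreducible and $d(\cF_1)=-2$. This means that $\cF_1$ has degree $-1$ on a general plane section.

The map in (3) has kernel $\cF_2$ by definition, and it is onto wherever $\cF$ is invertible. Composing it with \eqref{eqn_F}, we get a vector
\[
v\in B\otimes H^0(\cF_1(2))
\]
that spans $\ker M$ at all but finitely many points of the quadric.

The class group of a quadric cone is generated by a line, so (1) holds for a cone. On a smooth quadric, $\cF_1(2)$ has sections and total degree three, so its bidegree is $(2,1)$ or $(3,0)$ up to order. In the second case $v$ is constant on the lines of one ruling. Then $x\mapsto x*y$ has rank at most two for every value $y$ of $v$. There are only finitely many such points $y$, so $v$ is projectively constant. It follows that $M(x)y=0$ for all $x$, which is absurd. This proves (1).

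By (1) there is a resolution, which we may take over $K$,
\begin{equation}\label{eqn_F1}
0\longrightarrow\cO(-2)^2\xrightarrow{\ a^{\mathsf T}\ }\cO(-1)^2\longrightarrow\cF_1\longrightarrow0,\qquad\det a=Q.
\end{equation}
So $\cF_1(-1)$ and $\cF_2(-1)$ are acyclic, and hence so is $\cL(-1)$. In particular $\cL$ has no nonzero subsheaf of finite length. It is annihilated by $Q$ and $\bar Q$, so (2) holds. The map $\cL\to\cF_1(2)|_E$ is an isomorphism outside a finite set, and is therefore injective.
\end{proof}

We now recover the product from $\cL$ and the matrix $a$ of \eqref{eqn_F1}.

\begin{lemma}\label{lem_cone}
We have $B^*=H^0(\cL)$ over $F$. Let $r:A\times B\to F^8$ be a bilinear map whose coordinates are linearly independent and vanish in $H^0(\cL(1))$. Let $(x,z)\mapsto r'_x(z)$ be a bilinear map $A\times F^8\to F^4$ with linearly independent coordinates and $r'_x(r(x,y))=0$. Then there are an $F$-linear injection $\iota:K^2\to F^8$ and an $F$-linear bijection $\Gamma:K^2\to F^4$ such that
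\begin{equation}\label{eqn_chain}
r'_x(\iota(\xi))=\Gamma(a(x)\xi),
\end{equation}
and the presemifield is isotopic to $r(x,y)$ modulo $\iota(K^2)$.
\end{lemma}
\begin{proof}
The sheaf $\cF_1\oplus\cF_2$ is resolved by $a$, viewed as a $4\times4$ matrix over $F$. Lifting its inclusion in $\cF$ to the resolutions gives $F$-linear maps $n_x:B\to K^2$ and $n'_x:C\to K^2$, linear in $x$, with $a(x)n_x=n'_xM(x)$. Put
\[
\tilde r(x,y)=(x*y,\,n_xy)\in C\oplus K^2,\qquad\tilde r'_x(c,\xi)=a(x)\xi-n'_xc.
\]
The transposes of these maps form the mapping cone
\[
0\longrightarrow\cO(-2)^4\longrightarrow\cO(-1)^8\longrightarrow B^*\otimes\cO\longrightarrow\cL\longrightarrow0.
\]
Take global sections after twisting by $0$, $1$ and $2$. We find that $B^*=H^0(\cL)$, that the coordinates of $\tilde r$ are a basis of the kernel of $A^*\otimes B^*\to H^0(\cL(1))$, and that the coordinates of $\tilde r'$ are a basis of their relations with linear coefficients. So $r,r'$ differ from $\tilde r,\tilde r'$ only by changes of basis. For $\tilde r,\tilde r'$ the claim holds with $\iota(\xi)=(0,\xi)$.
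\end{proof}

\section{Proof of the main results}

It remains to determine $\cL$. In case (a), let $e$ be the point where $u=1$ and $\bar u=w=\bar w=0$. The conics $E_1,E_2$ meet in $e$ and its conjugate $\bar e$. For $\kappa\in K$, let $\cL_\kappa$ be the rational sheaf of pairs $(f,g)\in\cO_{E_1}(1)\oplus\cO_{E_2}(1)$ with
\[
g(e)=\kappa f(e),\qquad f(\bar e)=\bar\kappa g(\bar e).
\]

\begin{lemma}\label{lem_L}
In case {\rm(b)}, the sheaf $\cL$ is invertible and has degree one on each line. In case {\rm(a)}, after possibly transposing $M$ and renaming the coordinates, $\cL\cong\cL_\kappa$ with $\nu(\kappa)\ne1$.
\end{lemma}
\begin{proof}
The curve $E$ is nodal. So $\cL$ is the direct image of a line bundle on the curve obtained by separating the nodes where $\cL$ is not invertible. This set of nodes is stable under Frobenius.

If $E$ is a quadrilateral, the four nodes are not all separated. Otherwise acyclicity would make $\cL$ the direct sum of the structure sheaves of the sides. The quadric is smooth here, and $\cF_1(2)$ has degree one on some side. By Lemma \ref{lem_F}(3), it would have a nonzero section on that side vanishing at two nodes, which is impossible. In case (b) the four nodes are conjugate, so $\cL$ is invertible. Its degrees on the sides are equal and sum to four, as claimed.

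Now consider case (a), and suppose that a conjugate pair of nodes is separated. After exchanging $u$ and $w$ if needed when $\beta=0$, this pair is $\{e,\bar e\}$. Then $\cL(-1)$ is the sum of an acyclic line bundle on $E_1$ and its conjugate. That line bundle has degree $-1$ if $E_1$ is smooth, and degrees $0,-1$ if $E_1$ is a line pair. After exchanging $u$ and $\bar u$ if needed, it is $\cO_{E_1}(-\bar e)$. So $\cL\cong\cL_0$.

Next suppose that $\cL(-1)$ is invertible of degree zero on each component. Choose an isomorphism $\cL|_{E_1}\cong\cO_{E_1}(1)$ over $K$, and use its conjugate on $E_2$. This gives $\cL\cong\cL_\kappa$ with $\kappa\ne0$. Rescaling the isomorphism multiplies $\kappa$ by any element of norm one. Since $\cL(-1)\not\cong\cO_E$, we have $\nu(\kappa)\ne1$.

The only other possibility is that $E$ is a quadrilateral and $\cL$ is invertible of degree at least two on some side $\ell$. The sheaves $\cF_i(2)$ have degree at most two on $\ell$. So the degree of $\cL$ on $\ell$ is two, and both maps $\cL\to\cF_i(2)|_E$ are isomorphisms along $\ell$. Near $\ell$ we then have $\cF_1=\bar Q\cF$ and $\cF_2=Q\cF$, so $\cF$ and $\cL$ have the same fibres on $\ell$. Thus $M$ has rank three at every point of $\ell$. Its adjugate is cubic and nowhere zero on $\ell$, so the sheaves $\cF$ attached to $M$ and to $M^{\mathsf T}$ have degrees on $\ell$ summing to three. For $M^{\mathsf T}$ the degree is therefore one, and $M^{\mathsf T}$ falls under one of the preceding cases.
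\end{proof}

\noindent{\bf Proof of Theorem \ref{thm_main}.}
The first assertion is Lemma \ref{lem_fam}. Let $q\ge19$. If a nucleus is large, Lemma \ref{lem_two} gives (I) or (II). Otherwise $\Delta=Q\bar Q$ by Lemma \ref{lem_K3}, and Lemmas \ref{lem_F}--\ref{lem_L} apply. We put $a$ in the form given by Lemma \ref{lem_two} and write $\eta=a(x)\xi$.

{\it Case} (a). The sections
\begin{equation}\label{eqn_sec}
s=(-\bar\kappa\bar u,-\bar u),\quad\bar s=(-u,-\kappa u),\quad t=(w,0),\quad\bar t=(0,\bar w)
\end{equation}
form a basis of $H^0(\cL_\kappa)$ and identify $B$ with $K^2$. Substitution shows that the forms $r_1,\dots,r_4$ of (IV) vanish on $E_1$ and $E_2$. Together with their conjugates they are linearly independent, since $\nu(\kappa)\ne1$. The map $r'_x$ of Lemma \ref{lem_fam} is onto for $x=(1,0)$. So Lemma \ref{lem_cone} applies to $r$ and $r'$, and we solve \eqref{eqn_chain}.

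The first coordinate of $r'_x$ does not involve $\bar u$. Hence the first coordinate of $\Gamma(\eta)$ is $\rho\eta_1+\ov{\sigma\eta_2}$ for some $\rho,\sigma\in K$. Its coefficients of $\bar w,w,u$ give $\iota_1,\iota_2,\iota_3$ as in (IV). In the second coordinate, the coefficients of $u,\bar u$ show that $\Gamma$ is the map of Lemma \ref{lem_fam}, and the coefficient of $w$ gives $\iota_4$. Since $\Gamma$ is bijective, \eqref{eqn_cond} holds. So the presemifield is of type (IV).

{\it Case} (b). Here $\eta=x\xi+\gamma x^q\xi^{q^2}$ with $N(\gamma)\notin\{0,1\}$. A section of $\cL$ is given by arbitrary values at the four nodes. Choose $y_0\neq0$ over $L$ vanishing at the three nodes where $x_0=0$. Its conjugates $y_i$ form a basis and identify $B$ with $L$.

The supports of $x_0$ and $y_2$ have no side in common, so $x_0y_2=0$. The sections $x_0y_1$ and $x_1y_0$ are supported on the same side and vanish at its two nodes. Hence $x_0y_1+\kappa x_1y_0=0$ for some $\kappa\in L^*$. If $N(\kappa)=1$, we could rescale $y_0$ to make $\kappa=-1$, and the quotients $y_i/x_i$ would glue to a nonzero section of $\cL(-1)$. So $N(\kappa)\ne1$.

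We may therefore apply Lemma \ref{lem_cone} with $r=(P,R)$ as in (III) and with $r'_x$ the left side of \eqref{eqn_rel3}. Write $\iota(\xi)=(P_\xi,R_\xi)$ and $\Gamma(\eta)=\sum_{i=0}^3g_i\eta^{q^i}$. The coefficient of $x_3$ in \eqref{eqn_chain} gives $g_2=g_3=0$, and the other coefficients give
\[
R_\xi^q=g_0\xi,\qquad-P_\xi=g_0\gamma\xi^{q^2}+g_1\xi^q,\qquad-\kappa^qR_\xi=g_1\gamma^q\xi^{q^3}.
\]
As $\Gamma\ne0$, we have $g_0\ne0$. Rescaling $\xi$ and $\eta$, which preserves $N(\gamma)$, we may take $g_0=1$. Then $g_1=-\delta^q$ with $\delta=\kappa/\gamma$, and $N(\delta)\ne1$ because $\Gamma$ is bijective. The image of $\iota$ is the kernel of $(P,R)\mapsto P+\gamma R^{q^3}-\delta^qR^{q^2}$. So the presemifield is of type (III).
\qed

\medskip\noindent{\bf Proof of Theorem \ref{thm_count}.}
We may assume that $q$ is large. An equivalence class consists of at most six isotopy classes.

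We begin with the upper bounds. The class of (I) depends only on $N(\gamma)$. In (III), replacing $(x,y)$ by $(cx,dy)$ multiplies $\kappa$ by $(c/d)^{q-1}$ and $\gamma$ by $c^{q^3-1}d^{1-q^2}$. So the class depends only on $N(\kappa)$ and $N(\gamma)$. In case (a), scaling $w$ leaves at most three values of $\beta$. There are then $O(q^2)$ choices for $Q$, and so for the normal form of $a$. This bounds (II).

For (IV), the proof of Lemma \ref{lem_L} lets us fix one $\kappa$ of each norm. The space $\iota(K^2)$ depends on $\rho,\sigma$ only through their ratio. If $\nu(\zeta)=1$, replacing $(u,s)$ by $(\zeta u,\bar\zeta s)$ multiplies $r_1,r_2$ by $\zeta$ and fixes $r_3,r_4$. This has the same effect on $\iota(K^2)$ as multiplying $\rho$ by $\zeta$. So only the norm of the ratio matters, and we get $O(q^4)$ classes.

For the lower bound, take (IV) with $\lambda_1=\mu_1=\sigma=1$, $\lambda_2=\lambda$ and $\mu_2=\lambda^{-1}$. We require $\alpha=\lambda+\lambda^{-1}\notin F$ and $\rho\ne0$. We let $\kappa$ run through one element of each norm other than $0$, $1$ and $\nu(\lambda)^{-1}$. Then \eqref{eqn_cond} holds, and there are $(1-o(1))q^5$ triples $(\lambda,\kappa,\rho)$. Over $k$, the argument of Lemma \ref{lem_fam} shows that $M(x)$ is invertible wherever $Q\bar Qw\bar w\ne0$. So $\Delta$ is a multiple of $Q\bar Q$, and all triples have the same curve $E$, with $\beta=1$.

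We claim that $M$ has rank three at $\bar e$. There $r_1=r_2=r_3=r_4+\bar\kappa\bar r_4=0$. Suppose that $r=\iota(\xi)$ over $k$. The first two equations give $\xi_2=\bar\xi_1=0$, as $\lambda\notin F$. The third gives $\bar\xi_2=-\rho\xi_1$, and the last becomes $\bar\kappa\rho(\alpha-\bar\alpha)\xi_1=0$. So $r=0$, which forces $\bar s=t=\bar t=0$ and proves the claim. Consequently \eqref{eqn_sec} spans $\ker M$ at a general point of each conic.

An isotopy between two of these presemifields induces a projectivity $g$ of $\PP(A)$ preserving $E$. It preserves the line $w=\bar w=0$ and its polar line $u=\bar u=0$ with respect to the pencil. Up to conjugating $u$ or $w$, it is $(u,w)\mapsto(du,cw)$ with $c^2=\nu(d)$. So there are $O(q)$ choices for $g$.

Fix the first triple and $g$. Then the second quartic is determined, which leaves at most four values of $\lambda$. By the claim, the isotopy identifies the two line bundles $\cL_\kappa$. This determines $\nu(\kappa)$, and it determines the map on $B$ up to a scalar. It therefore determines the span of the coordinates of the second product, and so $\iota(K^2)$. Finally, $\rho$ is the third coordinate of the unique vector in $\iota(K^2)$ whose first two coordinates are $1$ and $-\bar\lambda^{-1}$. Thus each isotopy class contains $O(q)$ triples.
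\qed

\medskip\noindent{\bf Proof of Theorem \ref{thm_comm}.}
We first show that some nucleus is large. For $q\le9$, Lavrauw and Sheekey \cite{ls} proved that the semifield is a field or is equivalent to a Dickson semifield. So let $q\ge11$, and suppose that no nucleus is large. Permute the arguments of $T$ so that $M$ is symmetric.

Suppose that $\Delta$ is absolutely irreducible. By Lemma \ref{lem_K3}, we have $q\in\{11,13,16,17\}$. The $3\times3$ minors of $M$ define a finite scheme, which has length ten by the resolution in \cite{jozefiak}. Their ideal contains $\Delta$ and its partial derivatives, so the Tjurina numbers of the singular points of $X$ sum to at least ten. We compare this with the normal forms in \cite{artin}. If $q\ne16$, then $m\le8$ and the characteristic is at least $11$, so the sum equals $m$. If $q=16$, then $m\le3$. Each singularity then has the form $xy=z^{n+1}$, with $n$ exceptional curves and Tjurina number at most $n+1$, so the sum is at most six. Both cases are contradictory.

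Hence $\Delta=Q\bar Q$. Let $v$ be the vector in the proof of Lemma \ref{lem_F}. On the quadric we have $\adj M=c\,vv^{\mathsf T}$, where $c$ has no zeros or poles outside a finite set. If the quadric is smooth, comparing bidegrees gives $(3,3)=(4,2)$, which is false. So it is a cone with some vertex $o$, and $q$ is odd by Lemma \ref{lem_two}.

The sheaf $\cF_1$ is not invertible at $o$, so $M(o)$ has rank one or two. The derivative of $\Delta$ in the direction $o$ vanishes on the cone, which gives $v^{\mathsf T}M(o)v=0$. The quadratic form $M(o)$ is a product of two linear forms, so the coordinates of $v$ are linearly dependent. But $H^0(\cF)\to H^0(\cF_1(2))$ is injective, since $H^0(\cF_2)=0$. This contradiction shows that some nucleus is large.

In a commutative semifield the left and right nuclei lie in the middle nucleus, which therefore contains $K$. So $T(x,y,z)=\operatorname{Tr}_{K/F}(x^{\mathsf T}a(z)y)$ for a symmetric $2\times2$ matrix $a$ over $K$. The form $\det a$ involves only three linear forms, so it is reducible or a cone. By Lemma \ref{lem_two}, the first case gives the field. The second occurs only for odd $q$ and gives a single isotopy class, which must be that of Dickson's semifield.
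\qed

\end{document}
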